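# The Calderón problem for metrics and potentials with data on touching sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact manifold of dimension at least three, prescribe Dirichlet data for $-\Delta_g+q$ on an open part $D$ of the boundary and measure Neumann data on an open part $N$. We prove that if $D$ and $N$ touch, even at a single point, these data determine the smooth pair $(g,q)$ up to a diffeomorphism and the conformal gauge found by Daudé, Kamran and Nicoleau. There is no restriction on the geometry or the frequency. Touching cannot be dropped: on the ball there are non-conformal metrics with the same data on two almost complementary caps.

## 1. Introduction

### 1.1 Results

Throughout, $M$ is a compact connected manifold of dimension $n\ge3$ with nonempty boundary, and $\kappa=(n-2)/2$. Coefficients are real and smooth up to the boundary. We consider operators $L=-\Delta_g+q$ for which $0$ is not a Dirichlet eigenvalue. A potential $V$ at frequency $\lambda$ corresponds to $q=V-\lambda$.

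Let $u^f$ solve $Lu^f=0$ with boundary value $f$, and put $\Lambda f=\partial_\nu u^f$, with $\nu$ the outer unit normal. Let $D,N\subset\partial M$ be nonempty and open. Two operators have *the same $(D,N)$-data* if
$$\Lambda_1f=\Lambda_2f\ \text{ on }N\qquad\text{for all }f\in C_c^\infty(D).$$

We say that $D$ *touches* $N$ if some connected subset of $\overline N$ meets both $N$ and $\overline D$. This holds in each of the following cases:

- $\overline D\cap\overline N\ne\emptyset$ and $N$ has finitely many components;
- $D\cap N\neq\emptyset$;
- $\partial M$ is connected and $D\cup N$ is dense (a component of $\overline N$ missing $\overline D$ would be open and closed).

**Theorem 1.** *Suppose that $D$ touches $N$ and that $L_1,L_2$ have the same $(D,N)$-data. Then there are a diffeomorphism $\Phi$ of $M$ and a smooth function $w>0$, with $\Phi=\mathrm{id}$ and $w=1$ on $D\cup N$, such that*
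$$\Phi^*g_1=w^{2/\kappa}g_2,\qquad L_2(w\cdot u\circ\Phi)=w^{1+2/\kappa}\,(L_1u)\circ\Phi\quad\text{for all }u.\tag{1.1}$$

For disjoint $D$ and $N$, these transformations preserve the data, as observed in [DKN]. So the conclusion is exact.

**Corollary 2.** *Assume the hypotheses of Theorem 1.*

*(a) If $g_1=g_2$, then $q_1=q_2$.*

*(b) If $q_1=q_2=-\lambda$ is constant, then $w$ solves the gauge equation of [DKN],*
$$\Delta_{g_2}w+\lambda\big(w-w^{\frac{n+2}{n-2}}\big)=0 .$$
*Moreover $g_2=\Phi^*g_1$ if $D\cap N\ne\emptyset$, or if $D\cup N$ is dense and $\lambda\ge0$.*

**Theorem 3.** *(a) If $\overline D\cap\overline N=\emptyset$, the conclusion of Theorem 1 fails for every metric $g_1$ and a suitable $g_2$, with $q_1=q_2=0$.*

*(b) Let $M$ be the closed unit ball and $0<\epsilon<1$. Let $D=\{x_n<-\epsilon\}$ and $N=\{x_n>\epsilon\}$ in $\partial M$. For every $\lambda\in\mathbb R$ there are two metrics with the same $(D,N)$-data at frequency $\lambda$ that are not related by any conformal diffeomorphism. There are also distinct potentials on the Euclidean ball with the same $(D,N)$-data.*

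Thus, for smooth coefficients, the uniqueness questions (Q1)–(Q4) of [DKN] have positive answers modulo the gauge whenever the sets touch. The conjecture (Q5) of [DKN] says that connectedness of $\partial M$ suffices for uniqueness, and Theorem 3 disproves it. For $\epsilon=0$ the two caps touch and uniqueness returns.

### 1.2 Previous results

*Metrics.* The strongest result is the recent preprint [O1]: for $q=0$ and $D=N$, a smooth metric is determined up to isometry. The analytic case is due to Lee, Lassas and Uhlmann [LeU, LaU]. Joint recovery of $(g,q)$ up to gauge was known for analytic coefficients and $D=N$ [CLLT].

*Potentials.* Uniqueness was known in Euclidean domains with full data [SU], and with data on overlapping front and back faces [KSU]. It was also known on certain conformal products [DKSU, KS]. In dimension three, [UW] treats near-Euclidean metrics and recovery near a convex boundary patch.

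*Disjoint sets.* At a fixed frequency, uniqueness was known only in special configurations: interlaced arcs in the plane [IUY], and the two faces of a limiting Carleman weight [KS]. For the wave equation, that is, using all frequencies, touching sets suffice [LO]. The counterexamples of [DKN] are conformal metrics on cylinders with two ends; see [DKN2] for manifolds with corners.

Theorem 1 contains the theorem of [O1]. It allows an unknown potential, any frequency, and disjoint sets. To our knowledge, Corollary 2(a) is new even for $D=N$ in a general Euclidean domain.

### 1.3 Method

Section 2 shows that touching data determine the Dirichlet-to-Neumann map on a patch of $N$, up to a multiplication operator. The mechanism is that the difference of the two kernels is quasianalytic along $\overline N$, although the coefficients are only smooth.

We cannot then quote [O1], whose theorems concern Laplacians on compact manifolds. Sections 3 and 4 prove a purely local theorem instead. We borrow the strategy of [O1]: continue a mixed Green kernel towards the diagonal, and bootstrap using its flux through small spheres. We replace the spherical-harmonic estimate of [O1] by an energy identity for $\Delta_x-\Delta_y$ in a negatively curved conformal metric, in the spirit of the Mukhometov–Pestov identities. The bootstrap closes because conformal Killing operators have finite type, an idea used for vector fields in [O2]. The global argument in Section 5 is modelled on [LaU, LLS, O1]. No result of [O1, O2] is assumed.

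We use standard elliptic theory and unique continuation freely, together with two formulas. If $\tilde g=w^{2/\kappa}g=e^{2\Psi}g$ and $\pi$ is a 2-plane, then
$$\Delta_g(wu)=w^{1+2/\kappa}\Delta_{\tilde g}u+u\,\Delta_gw,\tag{1.2}$$
$$e^{2\Psi}\sec_{\tilde g}(\pi)=\sec_g(\pi)-\operatorname{tr}_\pi\nabla^2\Psi-|(\nabla\Psi)_{\pi^\perp}|^2.\tag{1.3}$$

## 2. From touching sets to one patch

Write $\gamma$ for the metric induced on $\partial M$.

**Theorem 4.** *Under the hypotheses of Theorem 1, there are a nonempty open set $\Gamma\subset N$ and $b\in C^\infty(\Gamma)$ such that $\gamma_1=\gamma_2$ on $\Gamma$, and $(\Lambda_1-\Lambda_2)f=bf$ on $\Gamma$ for all $f\in C_c^\infty(\Gamma)$.*

Let $P$ be the Poisson kernel, so that $u^f=\int P(\cdot,y)f(y)\,dS(y)$. It is smooth off the diagonal, and its derivatives of order $j$ are $O(\operatorname{dist}^{1-n-j})$. The kernel $k(x,y)=\partial_{\nu,x}P(x,y)$ of $\Lambda$ is symmetric. Since $\Lambda$ is a classical pseudodifferential operator with principal symbol $|\xi|_\gamma$ [LeU], in boundary coordinates
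$$k(y+v,y)=-c_n|v|_{\gamma(y)}^{-n}+E(y,v),\qquad |\partial_y^\alpha\partial_v^\beta E|\le C_{\alpha\beta}|v|^{1-n-|\beta|}.\tag{2.1}$$

A *Dirichlet solution* on a relatively open subset of $M$ is a smooth solution of $Lu=0$ that vanishes on $\partial M$. A function *vanishes to order $m$* at a point if its derivatives of order less than $m$ vanish there. It is *flat* if this holds for every $m$.

### 2.1 One operator

Fix $z\in\partial M$ and boundary normal coordinates centred at $z$, with $g(0)=I$. Put $r=|x|$, and let $B_R\subset M$ be the half-ball $\{r<R\}$. Norms are $L^2$ norms. We need a Carleman estimate of Aronszajn type with both signs of the parameter.

**Lemma 2.1.** *There are $r_0\le1$ and $\tau_0$ such that, for real $\tau$ with $|\tau|\ge\tau_0$,*
$$\|r^\tau e^{|\tau|\sqrt r}u\|\le\|r^\tau e^{|\tau|\sqrt r}Lu\|$$
*whenever $u\in C^\infty(M\setminus\{z\})$ is supported in $B_{r_0}$, vanishes on $\partial M$, and satisfies $|u|+r|\nabla u|=O(r^{2-\tau})$.*

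*Proof.* Cutting off at $r=\delta$ costs $O(\delta^{n/2})$, so we may assume that $u=0$ near $z$.

Put $t=\log r$ and compute in the metric $\hat g=r^{-2}g$. It differs from the standard cylinder metric by $O(e^t)$, with all derivatives. Hence $|\nabla t|^2-1$ and $\nabla^2t$ are $O(e^t)$, with all derivatives. Also $\partial_\nu t=0$ on $\partial M$, and
$$-r^{\kappa+2}Lr^{-\kappa}=\hat\Delta-\kappa^2+O(e^t),$$
where the error is a potential.

Let $\phi=\tau t+|\tau|e^{t/2}$ and $v=e^\phi r^\kappa u$. Then $e^\phi(\hat\Delta-\kappa^2)e^{-\phi}=S+A$, where
$$S=\hat\Delta+|\nabla\phi|^2-\kappa^2,\qquad A=-2\nabla\phi\cdot\nabla-\hat\Delta\phi .$$
Integrate by parts. There is no boundary term, since $v=\partial_\nu\phi=0$ on $\partial M$. For small $r_0$ and large $|\tau|$,
$$\begin{aligned}2\langle Sv,Av\rangle&=\int4\nabla^2\phi(\nabla v,\nabla v)+\big(4\nabla^2\phi(\nabla\phi,\nabla\phi)-\hat\Delta^2\phi\big)v^2\\&\ge c|\tau|^3\int e^{t/2}v^2-C|\tau|\int e^t|\nabla v|^2 .\end{aligned}$$
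Pairing $Sv$ with $e^tv$ gives
$$|\tau|\int e^t|\nabla v|^2\le C|\tau|^3\int e^tv^2+|\tau|^{-1}\|Sv\|^2 .$$
After decreasing $r_0$, we obtain $c|\tau|^3\int e^{t/2}v^2\le\|(S+A)v\|^2$. This absorbs the potential. In the metric $g$ it reads $c|\tau|^{3/2}\|e^\phi r^{-3/4}u\|\le\|e^\phi rLu\|$, which implies the claim. ∎

**Lemma 2.2 (Schwarz lemma).** *Let $R\le r_0$ and $m\ge\tau_0+2$. If $u$ is a Dirichlet solution on $B_R$ and $\partial_\nu u|_{\partial M}$ vanishes to order $m$ at $z$, then*
$$\|u\|_{B_s}\le C_R\,(6s/R)^{m-2}\|u\|_{B_R}\qquad(s\le R/2).$$
*In particular, if $\partial_\nu u$ is flat at $z$, then $u=0$ near $z$.*

*Proof.* The lowest nonzero Taylor term of $u$ is a harmonic polynomial. If its degree were at most $m$, it would have zero Cauchy data on $\{x_n=0\}$, which is impossible. So $u$ vanishes to order $m$. Apply Lemma 2.1 with $\tau=2-m$ to $\chi u$, where $\chi=1$ on $B_{R/2}$ and $\operatorname{supp}\chi\subset B_{3R/4}$. Caccioppoli's inequality bounds the commutator. ∎

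**Lemma 2.3 (interpolation at exponential cost).** *Let $y\in\partial M\setminus\{z\}$, and let $D'\subset\partial M$ be nonempty and open with $z\notin\overline{D'}$. There is a constant $A$ such that, for every large $m$, some $f_m\in L^2(D')$ satisfies*
$$\|f_m\|\le A^m,\qquad k(\cdot,y)-\Lambda f_m\ \text{ vanishes to order $m$ at }z.$$

*Proof.* Consider the multipoles
$$v=\sum_{|\alpha|<m}c_\alpha\,\partial_z^\alpha P(\cdot,z),$$
with derivatives taken along the boundary. They are Dirichlet solutions on $M\setminus\{z\}$, and $|v|+r|\nabla v|=O(r^{2-n-m})$.

Fix $s<r_0/4$ such that $B_{4s}$ avoids $y$ and $\overline{D'}$. Apply Lemma 2.1 with $\tau=n+m$ to $\chi v$, where $\chi=1$ on $B_{2s}$ and $\operatorname{supp}\chi\subset B_{3s}$. This gives
$$\|v\|_{M\setminus B_{s/2}}\le C^m\|v\|_{M\setminus B_s}.$$
Standard propagation of smallness gives $\theta\in(0,1)$ and $C$, independent of $v$, with
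$$\|v\|_{M\setminus B_s}\le C\|\partial_\nu v\|_{D'}^\theta\,\|v\|_{M\setminus B_{s/2}}^{1-\theta}.$$
This is local Hölder stability for the Cauchy problem, followed by a chain of three-ball inequalities [ARRV]. It holds up to $\partial M$ because odd reflection in normal coordinates gives an equation with Lipschitz leading coefficients.

The two inequalities and elliptic regularity near $y$ yield $|\partial_\nu v(y)|\le A^m\|\partial_\nu v\|_{D'}$. By the Riesz theorem there is $f_m$ with $\|f_m\|\le A^m$ and
$$\int_{D'}f_m\,\partial_\nu v\,dS=\partial_\nu v(y)$$
for all these $v$. By the symmetry of $k$, this is the assertion. ∎

### 2.2 Two operators

Assume that $L_1,L_2$ have the same $(D,N)$-data.

**Lemma 2.4.** *Let $y\in\partial M$ and $z\in\overline N\setminus\{y\}$. There is a Dirichlet solution $U$ of $L_2$ near $z$ such that $\partial_{\nu_2}U=k_1(\cdot,y)$ on $N$ near $z$.*

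*Proof.* Choose $D'\Subset D$ with $z\notin\overline{D'}$, and take $f_m$ from Lemma 2.3 for $L_1$. On a fixed half-ball, $P_1(\cdot,y)-u_1^{f_m}$ has norm $O(A^m)$. By Lemma 2.2 it tends to zero on a smaller half-ball. Hence $\Lambda_1f_m\to k_1(\cdot,y)$ near $z$.

The functions $\Lambda_j(f_{m+1}-f_m)$, $j=1,2$, are smooth near $z$ and agree there on $N$. Since $z\in\overline N$, they have the same Taylor series at $z$. So both vanish to order $m$. Lemma 2.2 for $L_2$ gives
$$\|u_2^{f_{m+1}}-u_2^{f_m}\|_{B_s}\le CA^m(6s/R)^{m-2}.$$
For small $s$ this is summable. Take $U=\lim u_2^{f_m}$. ∎

Write $dS_2=\varrho\,dS_1$. Equality of the data gives
$$k_1(x,y)=k_2(x,y)\varrho(y)\qquad(x\in N,\ y\in D,\ x\ne y).\tag{2.2}$$

**Lemma 2.5.** *The function $\varrho-1$ is flat at every $p\in\overline D\cap\overline N$.*

*Proof.* Choose $x_i\in N$ and $y_i\in D$ tending to $p$, with $v_i=x_i-y_i\neq0$ and $v_i/|v_i|\to e$. Write (2.2) in the variables $(y,v)$, apply $\partial_y^\alpha\partial_v^\beta$ at $(y_i,v_i)$, and multiply by $|v_i|^{n+|\beta|}$. By (2.1), the limit shows that
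$$|v|_{\gamma_1(y)}^{-n}-\varrho(y)|v|_{\gamma_2(y)}^{-n}$$
is flat at $(p,e)$. Therefore so is $(\gamma_2-\varrho^{2/n}\gamma_1)(v,v)$. Differentiating twice in $v$ shows that $\gamma_2-\varrho^{2/n}\gamma_1$ is flat at $p$. Taking determinants, $\varrho^2-\varrho^{2(n-1)/n}$ is flat at $p$, and the claim follows. ∎

*Proof of Theorem 4.* Let $\mathcal C$ be a component of $\overline N$ that meets $N$ and contains a point $p\in\overline D$. Choose a disc $\Gamma\subset\mathcal C\cap N$ with $p\notin\Gamma$. Fix $y\in\Gamma$ and put $F=k_1(\cdot,y)-k_2(\cdot,y)$.

By (2.2) and symmetry, $F=(\varrho-1)k_2(\cdot,y)$ on $D\setminus\{y\}$. So $F$ is flat at $p$.

Suppose that $F$ is flat at some $z\in\overline N\setminus\{y\}$. With $U$ from Lemma 2.4, the Dirichlet solution $U-P_2(\cdot,y)$ has Neumann data $F$ on $N$ near $z$. Its Neumann data are therefore flat at $z$, and it vanishes near $z$ by Lemma 2.2. Hence $F=0$ on $N$ near $z$.

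The flat points of $F$ thus form a nonempty open and closed subset of $\mathcal C\setminus\{y\}$. This set is connected, because punctured discs of dimension $n-1\ge2$ are connected. Hence $k_1=k_2$ on $\Gamma\times\Gamma$ off the diagonal.

By (2.1), $\gamma_1=\gamma_2$ on $\Gamma$. So on $\Gamma$ the operator $\Lambda_1-\Lambda_2$ has order zero and its kernel is supported on the diagonal. It is a multiplication operator. ∎

## 3. Continuation of product solutions

In this section, operators are second-order elliptic with smooth real coefficients. A function $\phi$ is a *Carleman weight* if $\nabla\phi\ne0$ and $\operatorname{tr}_\pi\nabla^2\phi>0$ for every 2-plane $\pi$ containing $\nabla\phi$, in the metric given by the principal part. This is Hörmander's subellipticity condition. It is conformally invariant, and it gives
$$\|e^{\tau\phi}u\|\le C\|e^{\tau\phi}Lu\|$$
for large $\tau$ and $u$ supported in a fixed compact set [H, Ch. 8]. In Euclidean space, a function $f(\log|x-c|)$ with $f'\ne0$ and $f''>0$ is a Carleman weight.

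Let $A\subset B$ be nonempty bounded open sets, with $B$ connected. Say that $x\in B$ has *exponent* $\theta$ if, on some neighbourhood of $x$,
$$|u|\le C\|u\|_{L^2(A)}^\theta\|u\|_{L^2(B)}^{1-\theta}$$
for all solutions $u$ on $B$. Applying the Carleman estimate to a cutoff of $u$ and optimizing $\tau$ gives the usual rule:

**(E)** Let $Q\subset B$ be compact and let $\phi$ be a Carleman weight near $Q$. Suppose that $\phi<\beta$ on $Q$ and $\phi<\alpha$ on $\partial Q\setminus A$. Then each $x\in\operatorname{int}Q$ with $\phi(x)>\alpha$ has exponent $(\phi(x)-\alpha)/(\beta-\alpha)$.

Points of $A$ have exponent $1$. By chains of balls, every point of $B$ has a positive exponent. These estimates are uniform under small smooth perturbations of the operator.

Given two operators, a *product solution* is a function $K(x,y)$ solving the first equation in $x$ and the second in $y$. The sum of the two operators is elliptic, so interior estimates and unique continuation apply to $K$. The next lemma is the classical common-basis argument; compare [O1, §3].

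**Lemma 3.1.** *Let $K$ be a bounded product solution on the cross $(A_1\times B_2)\cup(B_1\times A_2)$. Then $K$ extends as a product solution to the set of pairs $(x,y)$ having exponents $\theta_1+\theta_2>1$. Local bounds for the extension depend only on the sets, on $\sup|K|$, and on the exponents and their constants.*

*Proof.* Let $\mathcal H$ be the Hilbert space of $L^2$ solutions on $B_1$, and let $\iota:\mathcal H\to L^2(A_1)$ be restriction. The operator $S=\iota^*\iota$ is injective and $0\le S\le1$. For $m\ge0$, let $\Pi_m$ be its spectral projection for $(4^{-m-1},4^{-m}]$. Define product solutions on $B_1\times B_2$ by
$$K_m(\cdot,y)=S^{-1}\Pi_m\iota^*\big(K(\cdot,y)|_{A_1}\big).$$
Then $\|K_m(\cdot,y)\|_{\mathcal H}\le C2^m$. For $y\in A_2$ we have $K_m(\cdot,y)=\Pi_mK(\cdot,y)$, so the norm is at most $C$ and $\sum K_m=K$.

Apply the exponent inequality in $y$ to $\langle K_m(\cdot,y),u\rangle$ for unit vectors $u$. This gives $\|K_m(\cdot,y)\|_{\mathcal H}\le C2^{m(1-\theta_2)}$. Since $\|\iota\Pi_m\|\le2^{-m}$, the inequality in $x$ gives
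$$|K_m(x,y)|\le C2^{m(1-\theta_1-\theta_2)}.$$
So $\sum K_m$ converges locally uniformly on the stated set. It equals $K$ on $B_1\times A_2$, and hence on $A_1\times B_2$ by unique continuation. ∎

**Lemma 3.2.** *Let $\phi_1,\phi_2$ be Carleman weights for the two operators near $x_0,y_0$, vanishing at these points. Let $K$ be a product solution on $\{\phi_1(x)+\phi_2(y)>0\}$ near $(x_0,y_0)$. Then some product solution on a full neighbourhood of $(x_0,y_0)$ agrees with $K$ on an open set accumulating at $(x_0,y_0)$.*

*Proof.* In each factor take centred coordinates in which $\phi_j=x_n$. Fix small $c,R>0$ such that $\phi=x_n-c|x|^2$ is a Carleman weight for both operators on $|x|\le2R$. For small $\delta$, use in both factors
$$A=\{|x'|<R,\ \delta<x_n<2\delta\},\qquad B=\{|x'|<R,\ -\delta+\delta^3<x_n<2\delta\},$$
$$Q=\{|x'|\le R/2,\ -\delta+2\delta^3\le x_n\le\delta+\delta^3\}.$$
Then $K$ is bounded on the cross, and (E) applies with $\alpha=-\delta$ and $\beta=\delta-c\delta^2/2$. Every point of the segment $I=\{x'=0,\ 0\le x_n<\delta+\delta^3\}$ has exponent greater than $1/2$.

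Lemma 3.1 gives a product solution near $I\times I$. It equals $K$ near $\{0\}\times(I\cap A)$, and hence near $\{0\}\times(I\setminus\{0\})$. ∎

## 4. A local uniqueness theorem

**Theorem 5.** *Let $g_1,g_2$ be smooth metrics near $0\in\mathbb R^n$ for which the coordinates are harmonic. Let $G_j(x,y)$ be symmetric local fundamental solutions of $-\Delta_{g_j}$. Let $W$ be a small open ball with $0\in\partial W$. If $g_1=g_2$ on $W$ and $G_1=G_2$ on $W\times W$, then $g_1=g_2$ near $0$.*

Product solutions now refer to $\Delta_{g_1}$ in $x$ and $\Delta_{g_2}$ in $y$. The *mixed kernel*, equal to $G_1$ when $y\in W$ and to $G_2$ when $x\in W$, is a product solution off the diagonal.

After a linear change of coordinates and shrinking $W$, assume that $g_j(0)=I$ and that $W$ is tangent to $\{x_n=0\}$ from below. Dilate:
$$g_j^\ell(x)=g_j(\ell x),\qquad G_j^\ell(x,y)=\ell^{n-2}G_j(\ell x,\ell y),\qquad W^\ell=\ell^{-1}W.$$
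As $\ell\to0$, the metrics converge smoothly on compact sets to the Euclidean metric. The kernels converge off the diagonal to the Newton kernel, and $W^\ell$ increases to $\{x_n<0\}$.

### 4.1 Continuation to a fixed distance from the diagonal

**Lemma 4.1.** *Fix $0<\rho<1/10$, and let $Z=\{|y+e_n|\le2,\ \rho\le|x-y|\le10\rho\}$. For small $\ell$ there is a product solution $K^\ell$ near $Z$ that equals $G_1^\ell$ on $Z\cap\{|y+e_n|<1\}$. Moreover $\sup_Z|K^\ell-G_1^\ell|\to0$ as $\ell\to0$.*

*Proof.* All sets and weights below are chosen before $\ell$, so all bounds are uniform for small $\ell$.

*First cross.* Take $B_1=\{1<|x|<4\}$ and a ball $A_1\Subset B_1\cap\{x_n<0\}$. Take $B_2=B(0,\frac12)$ and $A_2=B(-e_n/8,\frac18)$. The points of $\{2\le|x|\le3\}$ have a common positive exponent. By (E) with the weight $|y+e_n/8|^{-2}$, the point $y=0\in\partial A_2$ has exponents arbitrarily close to $1$. So the mixed kernel continues to $\{2<|x|<3\}\times B(0,c_0)$ for some $c_0>0$.

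Replacing $\ell$ by $R\ell$, it continues to $\{2R<|x|<3R\}\times B(0,c_0R)$ for any fixed $R$. This continuation equals $G_1^\ell$ where $y\in RA_2$.

*Second cross.* Let $c$ lie in the plane $\Pi=\{x_n=-10\}$. For small $r$ and $\delta$ and large $R$, take
$$A_1=\{2.1R<|x-c|<2.9R\},\qquad B_1=\{(1+\delta)r<|x-c|<2.9R\},$$
$$A_2=B(c,r),\qquad B_2=B(c,c_0R/2).$$
Use (E) with the weights $\pm\log|\cdot-c|+\delta|\cdot-c|$. As $\delta\to0$, we obtain exponents arbitrarily close to
$$\theta_1=\frac{\log(|x-c|/r)}{\log(2.1R/r)},\qquad\theta_2=1-\frac{\log^+(|y-c|/r)}{\log(c_0R/2r)}.$$
Choose $r$, then $R$, then $\delta$. Lemma 3.1 gives a continuation near any prescribed compact subset of $O_c^+=\{|x-c|>|y-c|\}$. Exchanging the factors does the same for $O_c^-=\{|x-c|<|y-c|\}$.

Exhaust $O_c^+$ by the sets $\{\eta<|x-c|<\eta^{-1},\ |y-c|<(1-\eta)|x-c|\}$, and $O_c^-$ by their transposes. On these sets each continuation equals $G_2^\ell$ whenever $x\in W^\ell$. This follows by unique continuation from the centre $c$: in $y$ on a ball for $O_c^+$, and in $x$ on the intersection of a ball with $W^\ell$ for $O_c^-$.

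*Gluing.* The sets $O_c^\pm$ cover $Z$, since $\Pi$ is not the bisector of any pair in $Z$. For fixed $y$, the intersection of the $x$-slices of two of these sets is connected: inversion at $y$ makes it a convex open set, with at most one point removed. The intersection is also symmetric about $\Pi$. So each of its points is joined within it to $\{x_n<-9\}$.

Cover $Z$ by finitely many open sets, each relatively compact in some $O_c^\pm$. By compactness, the joining paths for their overlaps can be kept in compact subsets of the corresponding intersections. Take the continuations on sets containing these paths. By unique continuation they agree on the overlaps, and so define $K^\ell$.

We have $K^\ell=G_2^\ell=G_1^\ell$ when $x,y\in W^\ell$. By unique continuation, $K^\ell=G_1^\ell$ on $Z\cap\{|y+e_n|<1\}$. Every subsequential limit of $K^\ell$ is harmonic and equals the Newton kernel on that set, hence on $Z$. ∎

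### 4.2 The inductive step

Translate so that $B(-e_n,1)$ becomes the unit ball $\mathbb B$. The contact point is now on $\partial\mathbb B$. Drop $\ell$ from the notation, and write $g=g_1$, $G=G_1$, $\Delta=\Delta_g=g^{ij}\partial_i\partial_j$. Replace $\Delta_{g_2}$ by its positive multiple
$$\mathcal L=\Delta+h^{ij}\partial_i\partial_j,\qquad g_{ij}h^{ij}=0.$$
Then $h=0$ on $\mathbb B$.

For large $s$ and $\sigma\in[\frac14,\frac12]$, put
$$\rho=s^{-3},\qquad\varepsilon(y)=\exp\big(-s(|y|^{-2}-\sigma)\big),\qquad\Omega_m=\{\varepsilon<e^{-m\sqrt s}\}\quad(m=0,1,2).$$
The $\Omega_m$ are concentric balls between $\mathbb B$ and $2\mathbb B$. Given $a\geq5$, consider the statement:

**$H(s,\sigma)$.** There is a product solution $K$ on $\{y\in\Omega_0,\ \rho<|x-y|<10\rho\}$ such that $K=G$ for $y\in\mathbb B$, and $|K-G|\le\varepsilon(y)^a$.

**Proposition 4.2.** *There are $a,s_0,\ell_0$ such that, for $s\ge s_0$ and $\ell\le\ell_0$, $H(s,\sigma)$ implies $H(\frac32s,\ \sigma+2s^{-1/2})$.*

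*Proof.* All constants are independent of $s$, $\sigma$ and small $\ell$.

For a function $F$ vanishing when $y\in\mathbb B$, write $F\prec\varepsilon^b$ if $F$ and each of its derivatives is $O(\varepsilon(y)^{b-\delta})$ for every $\delta>0$. On $\Omega_1$, every power of $s$ is $O(\varepsilon^{-\delta})$. For $|y|\ge\frac12$, the function $\varepsilon$ changes by a bounded factor over distances $1/s$. Interpolation inequalities on balls of radius comparable to $\rho$ therefore give:

**(I)** If each derivative of $F$ is bounded by some power of $s$, it suffices to check the bound for $F$ itself.

**Step 1: the coefficient difference is small.** By interior estimates and (I),
$$K-G\prec\varepsilon^a\qquad(y\in\Omega_1,\ 2\rho\le|x-y|\le9\rho).\tag{4.1}$$
We have $h^{ij}\partial_{y_i}\partial_{y_j}G=-\mathcal L_y(K-G)$. Put $v=x-y$. Since $h$ is trace-free, the left side equals
$$c\,h_{ij}v^iv^j|v|_g^{-n-2}+O(|h||v|^{1-n}),\qquad c\neq0.$$
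Varying $v$ over $|v|=3\rho$ and using (I), we get
$$h\prec\varepsilon^a\quad\text{on }\Omega_1.\tag{4.2}$$

**Step 2: a negatively curved metric.** Let $\tilde g=\varepsilon^{-2}g$ on $\{\frac13<|y|<3\}$. Its sectional curvatures are at most $-cs\varepsilon^2$, by (1.3). Indeed, $|y|^{-2}$ is a Carleman weight, so the Hessian term is at most $-cs$ on planes nearly containing its gradient. On all other planes the gradient term, of order $s^2$, dominates.

Put $\mu=s\varepsilon(y)$. For fixed $y$, consider the *rescaled metric* $\mu^2\tilde g$ in the coordinates $s(x-y)$. On the unit ball it is uniformly positive and uniformly smooth, with curvature at most $-c/s$.

Let $d(x,y)$ be the $\tilde g$-distance, for $\frac12\le|y|\le2$ and $0<|x-y|\le10\rho$. It is smooth and has positive derivative along Euclidean rays from $y$. Also
$$\tfrac12|x-y|\le\varepsilon(y)\,d\le2|x-y|,\qquad\mu d\le20s^{-2}.\tag{4.3}$$
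In Steps 2–4, norms and covariant derivatives refer to $\tilde g\oplus\tilde g$. We have
$$|\nabla^2d|\le\frac Cd,\qquad|\tilde\Delta_xd-\tilde\Delta_yd|\le C\mu^3d^2,\qquad\nabla^2d(V,V)\ge\frac cs\,\mu^2d\,|V^\perp|^2.\tag{4.4}$$
Here $V^\perp$ consists of the components of $V=(V_1,V_2)$ normal to the geodesic joining $x$ and $y$.

To check (4.4), work in the rescaled metric, where $\mu=1$. The first bound is standard. The second follows from the expansion $\Delta d=(n-1)/d-\frac13d\operatorname{Ric}(\nabla d,\nabla d)+O(d^2)$ at both ends. For the third, let $J$ be the normal Jacobi field with end values $V^\perp$. The second variation formula gives
$$\nabla^2d(V,V)\ge\int_0^d\Big(|J'|^2+\frac cs|J|^2\Big)\ge\frac{c'}s\,d\,\big(|J(0)|^2+|J(d)|^2\big).$$

Set $d_0=e^{\sqrt s}$. If $d\ge d_0/2$, then $y\in\Omega_1$ by (4.3), and $\mu d\ge\varepsilon$. So (4.2) gives, in the original coordinates,
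$$|h|+|\partial h|\le(\mu d)^3\qquad\text{where }d\ge d_0/2.\tag{4.5}$$

**Step 3: $K$ continues to $d>d_0/2$.** Setting $K=G$ for $y\in\mathbb B$, we regard $K$ as defined on
$$\mathcal O=\{y\in\Omega_0,\ 0<|x-y|<10\rho:\ |x-y|>\rho\ \text{ or }\ y\in\mathbb B\}.$$
Let $\mathcal O_t=\mathcal O\cup\{y\in\Omega_0,\ |y|>\frac12,\ |x-y|<10\rho,\ d>t\}$. These sets are connected, and they equal $\mathcal O$ for large $t$. Continuations to them are unique, so they pass to increasing unions. It therefore suffices to show that a continuation to $\mathcal O_t$, with $t>d_0/2$, gives one to some $\mathcal O_{t'}$ with $t'<t$.

Take $(x_0,y_0)$ in the compact set $\{d=t,\ |x-y|\le\rho,\ |y|\ge1\}$. At the midpoint of the joining geodesic, exponentiate the normal hyperplane. Let $\beta$ be the signed distance to this hypersurface, positive at $x_0$. Then $\beta(x)-\beta(y)\le d(x,y)$, with equality at $(x_0,y_0)$.

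The Hessian of $\beta$ vanishes at the midpoint. By the Riccati equation, $\nabla^2\beta$ at $x_0$ and $-\nabla^2\beta$ at $y_0$ are bounded below on normal directions by
$$cs^{-1}\mu^2t-C\mu^3t^2\ge c's^{-1}\mu^2t .$$
Both vanish in the direction $\nabla\beta$. Hence $\beta-t/2$ is a Carleman weight for $\Delta$ at $x_0$. By (4.5), $-\beta-t/2$ is a Carleman weight for $\mathcal L$ at $y_0$. Their sum is positive only where $d>t$, so Lemma 3.2 applies.

Restrict each local continuation to a small box in the coordinates $\big(y,\frac{x-y}{|x-y|},|x-y|\big)$, whose outer radial face lies in $\{d>t\}$. The part of the box in $\{d>t\}$ is connected, so the continuation equals $K$ there. Any point of an overlap of two boxes, or of a box with $\mathcal O_t$, can be moved radially outward within the overlap until $d>t$. So the continuations glue. Compactness gives $t'$.

**Step 4: an energy estimate.** Let $P_1=\varepsilon^{\kappa+2}\Delta\varepsilon^{-\kappa}$ act in $x$, and $P_2=\varepsilon^{\kappa+2}\mathcal L\varepsilon^{-\kappa}$ in $y$. By (1.2), $P_1$ is $\tilde\Delta_x$ plus a potential of size $O(\mu^2)$. Write $|Pv|^2=|P_1v|^2+|P_2v|^2$.

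Let $\omega=(d-d_0)_+^\tau$, where $\tau\ge2$ is a constant fixed below. Let $v$ be smooth on $\{d\ge d_0\}$ and vanish for $|y|\le1$ and for $|x-y|\ge8\rho$. We claim that
$$\mathcal I:=\int\omega\mu^2\big(d|\nabla v|^2+d^{-1}v^2\big)\le Cs\int\omega\,d\,|Pv|^2.\tag{4.6}$$

Regard $h$ as an endomorphism using $g$, and define
$$b=\langle(I+h)\nabla_yd,\nabla_yd\rangle^{-1},\qquad\mathsf A=I\oplus\big(-b(I+h)\big),\qquad Y=\mathsf A\nabla d,$$
$$\mathsf J=(Yv)\,\mathsf A\nabla v-\tfrac12\langle\mathsf A\nabla v,\nabla v\rangle\,Y .$$
The choice of $b$ gives $Yd=0$. Hence $\langle\mathsf J,\nabla d\rangle=(Yv)^2$ exactly.

If $h=0$, a direct computation with $V=(\nabla_xv,-\nabla_yv)$ gives
$$\operatorname{div}\mathsf J=Yv\,(\tilde\Delta_x-\tilde\Delta_y)v+\nabla^2d(V,V)-\tfrac12\langle V,\nabla v\rangle(\tilde\Delta_xd-\tilde\Delta_yd).$$
In general, (4.4) and (4.5) show that $\mathsf A-(I\oplus-I)=O(\mu^3d^3)$ and $\nabla\mathsf A=O(\mu^3d^2)$. The second derivatives of $v$ enter only through the term $Yv\cdot\operatorname{div}(\mathsf A\nabla v)$, and
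$$\operatorname{div}(\mathsf A\nabla v)=P_1v-bP_2v+O\big(\mu^2|v|+\mu^3d^2|\nabla v|\big).$$
Therefore
$$\operatorname{div}\mathsf J\ge cs^{-1}\mu^2d|\nabla^\perp v|^2-C\mu^3d^2|\nabla v|^2-C|Yv|\big(|Pv|+\mu^2|v|\big).$$
Now use $\int\operatorname{div}(\omega\mathsf J)=0$, the inequality $\omega'\ge\omega/d$, Cauchy–Schwarz, and $\mu d\le20s^{-2}$. This gives
$$\int\omega\big(d^{-1}(Yv)^2+s^{-1}\mu^2d|\nabla^\perp v|^2\big)\le C\int\omega\,d\,|Pv|^2+Cs^{-2}\mathcal I.\tag{4.7}$$

It remains to control $v$ and its radial derivative. Fix $y$, and let $X=\nabla_xd$ and $\Theta(d)=\int_0^dt\,\omega(t)\,dt\le d^2\omega/\tau$. Integrate in $x$ the divergence of $\Theta\,(Xv\,\nabla_xv-\frac12|\nabla_xv|^2X)$ to get
$$\int\omega d\big((Xv)^2-|\nabla_x^\perp v|^2\big)\le\frac C\tau\int\omega\big(d|\nabla_xv|^2+d^3|\tilde\Delta_xv|^2\big).$$
Fix $\tau\geq2$ with $C/\tau\le\frac12$. Integrating the divergence of $\omega v^2X$, with $\tilde\Delta_xd\ge(n-1)/d$, gives the Hardy inequality
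$$\int\omega d^{-1}v^2\le C\int\omega d\,(Xv)^2 .$$
Finally, $|\nabla v|^2\le C\big(|\nabla^\perp v|^2+(Xv)^2+(Yv)^2\big)$. Multiply these inequalities by $\mu^2$, integrate in $y$, and use (4.7). We obtain
$$\mathcal I\le Cs\int\omega\,d\,|Pv|^2+Cs^{-1}\mathcal I,$$
which proves (4.6).

Apply (4.6) to $v=\chi\,\varepsilon(x)^\kappa\varepsilon(y)^\kappa(K-G)$. Here $\chi$ is a cutoff in $|x-y|/\rho$, equal to $1$ below $3$ and to $0$ above $8$. The terms of $Pv$ are commutators, bounded by (4.1), and the source $h^{ij}\partial_{y_i}\partial_{y_j}G$. Since $|x-y|\ge\varepsilon$ where $d\ge d_0$, we have $|Pv|\le C\varepsilon^{a-n-1}$.

Also $s\omega d\le C\varepsilon^{-\tau-2}$, and the volume element is comparable to $\varepsilon^{-2n}dx\,dy$. **Fix $a=\tau+2n+2$.** Then the right side of (4.6) is bounded, and so
$$\int_{\{d\ge2d_0,\ |x-y|\le3\rho\}}|K-G|^2\,dx\,dy\le C.$$
For $y\in\Omega_2\setminus\mathbb B$, put $r(y)=10d_0\varepsilon(y)\le10\varepsilon(y)^{1/2}$. Interior estimates on balls of radius $r(y)/10$ give
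$$|K|+|\partial_xK|\le C\varepsilon^{-n-1}\qquad\text{when }|x-y|=r(y).\tag{4.8}$$

**Step 5: the transfer operator is almost differential.** For $y\in\Omega_2$, and $u$ with $\Delta u=0$ near $\overline{B(y,t)}$, define
$$Tu(y)=\int_{|x-y|=t}\big(K\,\partial_\nu u-u\,\partial_\nu K\big)\,dS_g(x).$$
By Green's formula, this is unchanged when the sphere is deformed within the region where $K$ is defined and $u$ is harmonic. Keeping the sphere fixed locally in $y$ shows that $\mathcal LTu=0$. Also $Tu=u$ on $\mathbb B$. By unique continuation, $Tu=u$ for affine $u$.

Call a differential operator *reduced* if it has the form $\sum_je_j(y,\partial)$, where $e_j(y,\zeta)$ is a homogeneous polynomial of degree $j$ with $g$-trace-free coefficients. By division by $\Delta$, every differential operator agrees on harmonic functions with a reduced one of no greater order.

Take a homogeneous basis $p_\alpha$ of the Euclidean harmonic polynomials. Let $u_\alpha$ solve $\Delta u_\alpha=0$ in $4\mathbb B$ with boundary values $p_\alpha$. For affine $p_\alpha$ we have $u_\alpha=p_\alpha$. At each $y\in2\overline{\mathbb B}$, the reduced operators of order at most $j$ are dual to the span of the $u_\alpha$ of degree at most $j$. This holds for the Euclidean metric, and hence uniformly for fixed $j$ and small $\ell$.

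Fix an integer $m\ge4a+2n+3$. Let $\mathcal E=\sum_{j<m}e_j(y,\partial)$ be the reduced operator defined by
$$\mathcal Eu_\alpha=Tu_\alpha-u_\alpha\qquad(\deg p_\alpha<m).$$
Then $e_0=e_1=0$. Using $t=3\rho$ and (4.1), we see that $e_j\prec\varepsilon^a$.

If $u$ vanishes to order $m$ at $y$, take $t=r(y)$ instead. By (4.8) and Taylor's formula,
$$|Tu(y)|\le C\varepsilon^{(m-1)/2-n-1}\|u\|_{C^m}\le C\varepsilon^{2a}\|u\|_{C^m}.$$
Every harmonic function agrees to order $m$ at $y$ with a combination of the $u_\alpha$ of degree less than $m$. Hence
$$|(Tu-u-\mathcal Eu)(y)|\le C\varepsilon^{2a}\|u\|_{C^m(B(y,\rho/10))}.\tag{4.9}$$

**Step 6: improvement of the exponent.** Let $u=u_\alpha$ have degree at most $m$. By (4.9) and (I), $Tu-u-\mathcal Eu\prec\varepsilon^{2a}$. Apply $\mathcal L$. Since $\mathcal LTu=0$ and $h^{ij}\partial_i\partial_j\mathcal Eu\prec\varepsilon^{2a}$, we find
$$h^{ij}\partial_i\partial_ju+[\Delta,\mathcal E]u\prec\varepsilon^{2a}.$$
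So the reduced form of this operator has coefficients $\prec\varepsilon^{2a}$. For $j\ge2$, its coefficient of order $j+1$ gives
$$\mathcal K_je_j+\big(\text{linear differential expressions in the }e_i,\ i>j\big)\prec\varepsilon^{2a}.\tag{4.10}$$
Here $\mathcal K_j$ is a first-order operator whose principal symbol at $\xi$ is the conformal Killing symbol
$$e(\zeta)\longmapsto2\langle\xi,\zeta\rangle_g\,e(\zeta)\pmod{|\zeta|_g^2}.$$
This symbol is injective for every *complex* $\xi\ne0$. Indeed, $|\zeta|^2_g$ is irreducible for $n\ge3$ and divides no nonzero trace-free polynomial.

Apply the Nullstellensatz to the maximal minors of the Euclidean symbol, and use Cramer's rule. For some $l$, every derivative of order $l$ of $e$ is then a linear combination of derivatives of order $l-1$ of the Euclidean operator applied to $e$. Absorbing the perturbation for small $\ell$, we get pointwise
$$|\partial^le|\le C\sum_{i<l}\big(|\partial^ie|+|\partial^i\mathcal K_je|\big).$$
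The $e_j$ vanish on $\mathbb B$, and $\varepsilon$ increases along rays from the origin. Gronwall's inequality along these rays, (I), and descending induction in (4.10) give $e_j\prec\varepsilon^{2a}$ for all $j$. With (4.9),
$$|Tu(y)-u(y)|\le C\varepsilon^{2a-1}\|u\|_{C^m(B(y,\rho/10))}\qquad(y\in\Omega_2).$$

Put $\rho'=(\frac32s)^{-3}>\rho/4$, and define
$$K'(x,y)=T\big(G(x,\cdot)\big)(y)\qquad(y\in\Omega_2,\ \rho'<|x-y|<10\rho'),$$
using $t=\rho/10$. This is a product solution, it equals $G$ for $y\in\mathbb B$, and
$$|K'-G|\le C\varepsilon^{2a-2}\le\varepsilon^{3a/2}$$
for large $s$. This implies $H(\frac32s,\sigma+2s^{-1/2})$. ∎

*Proof of Theorem 5.* Enlarge $s_0$ so that $2\sum_{j\ge0}s_j^{-1/2}\le\frac14$, where $s_j=(3/2)^js_0$. By Lemma 4.1, $H(s_0,\frac14)$ holds for some $\ell\le\ell_0$, which we now fix. By induction, $H(s_j,\sigma_j)$ holds for all $j$, with $\sigma_j\le\frac12$. Letting $j\to\infty$ in (4.2) gives $h=0$ on $\sqrt2\,\mathbb B$.

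Thus $g_2=cg_1$ near the contact point. The coordinates are harmonic for both metrics, so $(n-2)\nabla c=0$. Since $c=1$ on $W$, the metrics agree. ∎

## 5. Proof of Theorem 1

**Step 1: a common exterior region.** Start from Theorem 4. A conformal change (1.1) with $\Phi=\mathrm{id}$ and $w|_{\partial M}=1$ alters $\Lambda$ only by a multiplication operator. We use such a change to match the boundary jets.

In the respective boundary normal coordinates write $g_j=dt^2+\gamma_j(t)$. For $m\ge1$, the term of order $1-m$ in the symbol of $\Lambda$ is
$$(2|\xi|)^{1-m}\Big[\tfrac14\big(\operatorname{tr}_\gamma\partial_t^m\gamma-\partial_t^m\gamma(e,e)\big)+\partial_t^{m-2}q\Big],\qquad e=\xi^\sharp/|\xi|,$$
plus terms with fewer normal derivatives of $\gamma$ and $q$ ([LeU], [DKSU, §8]). The potential is absent for $m=1$.

Suppose that the lower jets agree on $\Gamma$. The two symbols differ by a function independent of $\xi$, so $\partial_t^m(\gamma_1-\gamma_2)$ is a multiple of $\gamma_1$. A conformal factor $1+c(x')t^m$ removes this difference and preserves the lower jets. For $m=1$ this forces $b=0$. For $m\ge2$ it forces $\partial_t^{m-2}q_1=\partial_t^{m-2}q_2$.

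By Borel's lemma, after one conformal change and shrinking $\Gamma$, all jets of $(g_j,q_j)$ agree on $\Gamma$, and so do the local Dirichlet-to-Neumann maps.

Push the boundary outward over a disc $\Gamma_0\Subset\Gamma$, adding a connected open cap $E$. Extend both operators by the same coefficients on $E$. This gives smooth compact manifolds $X_1,X_2$. If the cap is thin, zero is still not a Dirichlet eigenvalue.

The Green functions of $X_1$ and $X_2$ agree on $E\times E$. Indeed, a solution on $X_1$ with source in $E$ has a trace on $\partial M$ supported in $\Gamma$. Replacing it inside $M$ by the $L_2$-solution with that trace preserves the Cauchy data on $\Gamma$, and so gives the solution on $X_2$.

**Step 2: evaluation functionals.** Fix a ball $U\Subset E$. For $f\in C_c^\infty(U)$, let $v_j^f=L_j^{-1}f$ on $X_j$, with zero boundary values. Let $t_j$ be a boundary defining function of $X_j$. For $x\in X_j$, define the functional
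$$I_j(x):f\mapsto(v_j^f/t_j)(x).$$
We use three facts.

1. The functionals $I_j(x)$ and $I_j(x')$ are linearly independent for $x\ne x'$.
2. If $I_j(x)f_0\ne0$ and $x$ is interior, suitable ratios $v_j^f/v_j^{f_0}$ form coordinates at $x$.
3. If $I_j(x)f_0\neq0$ and $x\in\partial X_j$, some such ratio has nonzero differential at $x$.

A failure of any of these would give a nontrivial combination of Green or Poisson kernels, and their first derivatives in the pole, that vanishes on $U$. By unique continuation it would vanish away from its poles. This contradicts its singularities.

A *match* consists of a connected open set $W$ with $E\subset W\subset X_2^\circ$, and smooth maps $\Phi:W\to X_1^\circ$ and $w>0$, equal to $\mathrm{id}$ and $1$ on $E$, such that
$$\Phi^*g_1=w^{2/\kappa}g_2,\qquad v_2^f=w\cdot v_1^f\circ\Phi\quad\text{for all }f.$$
By fact 1, matches are injective and agree on overlaps. Take the maximal one.

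It satisfies (1.1) on $W$. Indeed, by (1.2) the two sides differ by a multiplication operator, and this annihilates all $v_1^f$. Unique continuation in $y$ from $U$ then gives
$$G_2(x,y)=w(x)w(y)\,G_1(\Phi x,\Phi y)\qquad(x,y\in W).\tag{5.1}$$

On $W$ we have $I_2=\vartheta\,I_1\circ\Phi$, where $\vartheta=w\,(t_1\circ\Phi)/t_2$. By compactness of $X_1$ and fact 1, both $\Phi$ and $\vartheta$ extend continuously to $\overline W$, with $\vartheta>0$.

Corresponding ratios $R_j=v_j^f/v_j^{f_0}$ satisfy $|dR_2|=w^{1/\kappa}|dR_1|\circ\Phi$. Facts 2 and 3, applied on each side, show that $w$ and $1/w$ are bounded near every point of $\overline W$. Hence $t_1\circ\Phi$ is comparable to $t_2$. So $\Phi$ sends the points of $\overline W\cap X_2^\circ$ to interior points.

**Step 3: the match is global.** Suppose that $W\ne X_2^\circ$. Then some coordinate ball in $W$ touches $\partial W$ at an interior point $p$. We have $p\notin E$, and $\Phi(p)\notin E$ by fact 1.

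Choose $f_0$ with $v_2^{f_0}(p)>0$; then $v_1^{f_0}(\Phi p)>0$ as well. Near these points put
$$\hat g_j=(v_j^{f_0})^{2/\kappa}g_j,\qquad\hat G_j(x,y)=\frac{G_j(x,y)}{v_j^{f_0}(x)\,v_j^{f_0}(y)}.$$
By (1.2), the ratios $v_j^f/v_j^{f_0}$ are $\hat g_j$-harmonic, and $\hat G_j$ is a symmetric fundamental solution for $\hat g_j$. On $W$, the map $\Phi$ is an isometry of these metrics.

Choose $n$ ratios that are coordinates at $p$. Their partners are coordinates at $\Phi(p)$, because the Gram matrices of the differentials agree in the limit. In these charts $\Phi$ is the identity on $W$, and $W$ contains a Euclidean ball touching $p$.

By (5.1), Theorem 5 applies, so $\hat g_1=\hat g_2$ near $p$. All the ratios then agree near $p$ by unique continuation. This extends the match, a contradiction.

So $W=X_2^\circ$. Exchanging the two manifolds and using fact 1 shows that $\Phi$ is a diffeomorphism of the interiors.

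**Step 4: smoothness at the boundary.** Put $\varphi=w^{-1/\kappa}$ and $\eta=|\nabla\varphi|^2/(2\varphi)$, using the metric $g_2$. Let $B=\Phi^*\mathrm{Sch}_{g_1}-\mathrm{Sch}_{g_2}$ be the difference of the Schouten tensors. Their conformal transformation law gives
$$\nabla^2\varphi=\eta\,g_2+\varphi B,\qquad d\eta=B(\nabla\varphi,\cdot).\tag{5.2}$$
By Step 2, $\varphi^{\pm1}$, $d\Phi$ and $B$ are bounded. Gronwall's inequality bounds $\nabla\varphi$.

The second derivatives of a conformal map are smooth functions of $\Phi,d\Phi,\varphi,d\varphi$. Together with (5.2), this gives a closed first-order system for these four quantities. Hence all their derivatives are bounded. So $\Phi$ and $w$, and likewise $\Phi^{-1}$, are smooth up to the boundary.

Since $\Phi$ fixes $\overline E$, it preserves $M$. Undoing the conformal change of Step 1, we obtain (1.1) for the original operators, with $\Phi=\mathrm{id}$ and $w=1$ on $\Gamma_0$.

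**Step 5: the boundary values.** Let $f\in C_c^\infty(D)$ have small support. The $L_2$-solutions $u_2^f$ and $w\cdot u_1^f\circ\Phi$ have the same Cauchy data on $\Gamma_0\setminus\operatorname{supp}f$, so they coincide. Thus $f=w\cdot f\circ\Phi$ on $\partial M$ for all such $f$. It follows that $\Phi=\mathrm{id}$ and $w=1$ on $D$.

Now let $x\in N$. For all $f$ supported in a small open subset of $D$ away from $x$ and $\Phi x$,
$$\Lambda_1f(x)=\Lambda_2f(x)=w(x)^{1+1/\kappa}\Lambda_1f(\Phi x).$$
By symmetry of $k_1$ and unique continuation, $P_1(\cdot,x)=w(x)^{1+1/\kappa}P_1(\cdot,\Phi x)$. Hence $\Phi x=x$ and $w(x)=1$. ∎

*Proof of Corollary 2.* (a) On $N$ we have $\Phi=\mathrm{id}$, $d\Phi=\mathrm{id}$ and $w=1$. The metrics $g$ and $\Phi^*g=w^{2/\kappa}g$ have the same mean curvature there, so $dw=0$ on $N$. Uniqueness for the first-order system of Step 4 gives $\Phi=\mathrm{id}$ and $w=1$ on $M$.

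(b) Put $u=1$ in (1.1) to get the equation. If $D\cap N\ne\emptyset$, then $\Lambda_2f=\Lambda_1f+f\,\partial_\nu w$ on this set, so $\partial_\nu w=0$ there. Unique continuation for $w-1$ gives $w=1$. If $D\cup N$ is dense, then $w=1$ on $\partial M$, and for $\lambda\ge0$ the maximum principle gives $w=1$. ∎

## 6. Proof of Theorem 3

**(a)** Let $w>0$ be $g_1$-harmonic, with $w=2^n$ on $D$ and $w=2^{n-2}$ on $N$. Put $g_2=w^{2/\kappa}g_1$. By (1.2), for $f\in C_c^\infty(D)$,
$$\Lambda_2f=w^{-n/(n-2)}\Lambda_1(wf)=\Lambda_1f\quad\text{on }N.$$
But $\gamma_1\ne\gamma_2$ on $N$, which the conclusion of Theorem 1 excludes.

**(b)** We use transfer matrices. A different use of them, for waves on closed manifolds, appears in [Y].

*The coefficients.* The Möbius map $\xi=(2x',1-|x|^2)/|x-e_n|^2$ sends the ball to a half-space. With $t=\log|\xi|$, it identifies $M\setminus\{\pm e_n\}$ with $\mathbb R\times S$, where $S\subset\mathbb S^{n-1}$ is a closed hemisphere. The Euclidean metric becomes $\Omega^2(dt^2+g_S)$, with $\Omega=\frac12|x-e_n||x+e_n|$. On $\partial M$ we have $x_n=\tanh t$, so $D\subset\{t<-\epsilon\}$ and $N\subset\{t>\epsilon\}$.

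Let $X=x_1\partial_2-x_2\partial_1$. For $0\le a\in C_c^\infty(-\epsilon,\epsilon)$, define
$$q_a=\Omega^{-2}a(t),\qquad\sigma_a=I+q_a\,X\otimes X,\qquad g_a=(\det\sigma_a)^{1/(n-2)}\sigma_a^{-1}.$$
These are smooth on the closed ball. The equation $\Delta_{g_a}u=0$ is $\operatorname{div}(\sigma_a\nabla u)=0$. For $U=\Omega^\kappa u$, the equations $(-\Delta+q_a)u=0$ and $\Delta_{g_a}u=0$ become
$$(\partial_t^2+\Delta_S-\kappa^2)U=a(t)\,\mathcal YU,$$
with $\mathcal Y=1$ and $\mathcal Y=-X^2$ respectively.

*The data.* Expand in joint eigenfunctions of $\mathcal Y$ and the Dirichlet Laplacian on $S$. For boundary data supported in $D$, each coefficient is the unique bounded solution of
$$-v''+(\mu^2+e\,a)v=F.$$
Here $\mu>0$ and $e\ge0$, and $F$ is independent of $a$ and supported in $t<-\epsilon$.

A homogeneous solution has the form $c_+e^{\mu t}+c_-e^{-\mu t}$ on each side of $\operatorname{supp}a$. Let $\mathsf T(a)\in SL_2(\mathbb R)$ send the left coefficients to the right ones. For $t>\epsilon$,
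$$v(t)=\frac1{2\mu\,\mathsf T(a)_{11}}\int e^{-\mu(t-t')}F(t')\,dt'.$$
So the $(D,N)$-data depend only on the entries $\mathsf T(a)_{11}$.

Translating $a$ conjugates $\mathsf T$ by a diagonal matrix. Reflecting $a$ changes
$$\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}\quad\text{to}\quad\begin{pmatrix}\alpha&-\gamma\\-\beta&\delta\end{pmatrix}.$$
For a sum of separated translates of one block, $\mathsf T_{11}$ is a polynomial in the quantities $\alpha$, $\delta$ and $\beta\gamma$ of the block. It is therefore unchanged when every block is reflected in place.

Let $\chi$ be a smooth even bump supported in $[-\frac14,\frac14]$, positive and real-analytic inside. For $0<\ell<\epsilon/17$, put $a_j(t)=\sum_{m\in\Sigma_j}\chi(t/\ell-m)$, where
$$\Sigma_1=\{0,6,13\}+\{0,1,3\},\qquad\Sigma_2=\{0,6,13\}+\{0,2,3\}.$$
The distinct potentials $q_{a_1},q_{a_2}$ have the same data. So do the metrics $g_{a_1},g_{a_2}$ at frequency zero.

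*The metrics are not conformally diffeomorphic.* Write $g_S=d\theta^2+\sin^2\theta\,d\varphi^2+\cos^2\theta\,g_{\mathbb S^{n-3}}$, with $X=\partial_\varphi$, and put $b=\sin^{-2}\theta$. Then $g_a$ is conformal to
$$d\varphi^2+(a+b)\big(dt^2+d\theta^2+\cos^2\theta\,g_{\mathbb S^{n-3}}\big).$$
A product with a line is conformally flat only if the other factor has constant curvature. The totally geodesic $(t,\theta)$-surfaces of that factor have curvature
$$-\frac{2b^3+6ab^2+(a''-4a)b+aa''-a'^2}{2(a+b)^3}.$$
If this is constant on an open set, then $a''=4a+6a^2$ on an interval. Inside a bump, analyticity would extend this identity to the maximum of the bump, where it is false.

So the points near which $g_{a_j}$ is not conformally flat form exactly the nine slabs $\{t\in\operatorname{supp}a_j\}$. A conformal diffeomorphism would preserve or reverse their order. It would also preserve the length $L$ of each gap between them, because the conformal capacity $\inf\int|dv|^n$ between the two ends of a gap equals $|S|L^{1-n}$. But the consecutive differences in $\Sigma_1$ and $\Sigma_2$ are
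$$(1,2,3,1,2,4,1,2)\qquad\text{and}\qquad(2,1,3,2,1,4,2,1),$$
and these sequences differ even after reversal.

*Other frequencies.* Fix $\lambda$. For small $\delta>0$, the implicit function theorem gives smooth $w_j>0$ with
$$\Delta_{g_{a_j}}w_j=\lambda\delta^2w_j^{1+2/\kappa},\qquad w_j|_{\partial M}=1.$$
Put $g_j=\delta^2w_j^{2/\kappa}g_{a_j}$. By (1.2),
$$\Delta_{g_{a_j}}(w_ju)=\delta^2w_j^{1+2/\kappa}(\Delta_{g_j}+\lambda)u .$$
So $\lambda$ is not a Dirichlet eigenvalue of $g_j$. The $(D,N)$-data of $g_j$ at frequency $\lambda$ are $\delta^{-1}$ times those of $g_{a_j}$ at frequency zero, and therefore agree for $j=1,2$. ∎

## References

[ARRV] G. Alessandrini, L. Rondi, E. Rosset, S. Vessella, *The stability for the Cauchy problem for elliptic equations*, Inverse Problems 25 (2009).

[CLLT] C. I. Cârstea, T. Liimatainen, Y.-H. Lin, W. Trad, *The conformal Poisson embedding method for the anisotropic Calderón problem with a potential*, arXiv:2610.13592.

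[DKN] T. Daudé, N. Kamran, F. Nicoleau, *On the hidden mechanism behind non-uniqueness for the anisotropic Calderón problem with data on disjoint sets*, arXiv:1701.09056.

[DKN2] T. Daudé, N. Kamran, F. Nicoleau, *A survey of non-uniqueness results for the anisotropic Calderón problem with disjoint data*, arXiv:1803.00910.

[DKSU] D. Dos Santos Ferreira, C. Kenig, M. Salo, G. Uhlmann, *Limiting Carleman weights and anisotropic inverse problems*, Invent. Math. 178 (2009).

[H] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[IUY] O. Imanuvilov, G. Uhlmann, M. Yamamoto, *Inverse boundary value problem by measuring Dirichlet data and Neumann data on disjoint sets*, Inverse Problems 27 (2011).

[KS] C. Kenig, M. Salo, *The Calderón problem with partial data on manifolds and applications*, Anal. PDE 6 (2013).

[KSU] C. Kenig, J. Sjöstrand, G. Uhlmann, *The Calderón problem with partial data*, Ann. of Math. 165 (2007).

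[LaU] M. Lassas, G. Uhlmann, *On determining a Riemannian manifold from the Dirichlet-to-Neumann map*, Ann. Sci. École Norm. Sup. 34 (2001).

[LeU] J. Lee, G. Uhlmann, *Determining anisotropic real-analytic conductivities by boundary measurements*, Comm. Pure Appl. Math. 42 (1989).

[LLS] M. Lassas, T. Liimatainen, M. Salo, *The Poisson embedding approach to the Calderón problem*, Math. Ann. 377 (2020).

[LO] M. Lassas, L. Oksanen, *An inverse problem for a wave equation with sources and observations on disjoint sets*, Inverse Problems 26 (2010).

[O1] OpenAI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, *Determination of a metric and a unitary connection from one boundary patch*, preprint, October 2026, github.com/openai/math.

[SU] J. Sylvester, G. Uhlmann, *A global uniqueness theorem for an inverse boundary value problem*, Ann. of Math. 125 (1987).

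[UW] G. Uhlmann, Y. Wang, *The partial data Calderón problem in dimension three*, arXiv:2606.10247; *The Calderón problem for near-Euclidean metrics*, arXiv:2606.26540.

[Y] L. Ylinen, *Uniqueness and nonuniqueness in the disjoint data inverse problem: a sharp spectral threshold*, arXiv:2610.00871.
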